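\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Tate}{\widehat H}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title{The Berger problem for Finsler metrics in odd dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Smith inequality which compares the length filtration of the free loop space of an odd-dimensional sphere with its filtration by degree, and we use it to determine the length spectra of Finsler metrics all of whose geodesics are closed. Namely, up to scale, every such metric on a simply connected closed manifold of odd dimension has the same lengths of closed geodesics, and of prime closed geodesics, as a Katok metric. The two metrics also have the same volume, and their manifolds of closed geodesics of any given length have the same integral homology and Morse index. No curvature, symmetry or reversibility condition is imposed. The Riemannian problem on spheres of dimension at least four was solved by Radeschi--Wilking (2017). Our argument uses the $\Z_p$-action by rotation of loops for all primes $p$.
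\end{abstract}

\section{Introduction}\label{sec:intro}

A metric is called \emph{Besse} if all its geodesics are closed, and \emph{Zoll} if in addition all prime geodesics have the same length. Berger conjectured that for Riemannian metrics on simply connected manifolds the two notions agree (see \cite{besse,RW}). For spheres one has:

\begin{thm}[Gromoll--Grove \cite{GG}, Radeschi--Wilking \cite{RW}]\label{thm:RW}
Every Riemannian Besse metric on $S^n$, with $n=2$ or $n\ge4$, is Zoll.
\end{thm}

For Finsler metrics this fails, because of the examples of Katok \cite{katok} studied by Ziller \cite{ziller}. We recall them for odd $n$. Choose $\omega_0,\dots,\omega_n\in(0,1)$ with
\[
\omega_j+\omega_{n-j}=1 .
\]
Give $S^n$ the round metric whose great circles have length $2$. Let $W$ be the Killing field which rotates the $j$-th coordinate plane, $0\le j<n/2$, with angular speed $\pi(2\omega_j-1)$. The \emph{Katok metric} $F_\omega$ is dual to the norm $|p|+p(W)$ on $T^*S^n$. Under the usual identification of $T^*S^n\setminus0$ with the cone
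\[
\Big\{z\in\C^{n+1}\setminus 0:\ \sum z_jz_{n-j}=0\Big\},
\]
its geodesic flow is $z_j\mapsto e^{2\pi i\omega_jt}z_j$. For rational $\omega$ it is Besse, and it is Zoll only if all $\omega_j=1/2$.

The Finsler form of Berger's problem is therefore whether these examples account for all length spectra of Besse metrics. On $S^2$ one can appeal to the theory of Seifert fibrations; see \cite{CGM}, and \cite{BFIMZ} for constant flag curvature. In higher dimensions there is no such classification of circle actions, and the reversal of loops used in \cite{RW} is no longer a symmetry. The closest result we know is that of Mazzucchelli--Radeschi \cite{MR}: the periodic points of given period on a convex Besse hypersurface in $\R^{2n}$ form an integral homology sphere.

Let $\phi^t$ be the geodesic flow of a Finsler metric $F$ on its unit sphere bundle $\Sigma$. For $t>0$ put $Z_t=Z_t(F)=\operatorname{Fix}(\phi^t)$. This is the space of closed geodesics of length $t$. We solve the problem in all odd dimensions:

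\begin{thm}\label{thm:main}
Let $F$ be a Besse Finsler metric on a simply connected closed manifold $M$ of odd dimension $n$. After multiplying $F$ by a constant, there is a Katok metric $F_\omega$ on $S^n$, with $\omega$ rational, such that for every $t>0$ the manifolds $Z_t(F)$ and $Z_t(F_\omega)$ have the same integral homology and the same Morse index. The two metrics have the same lengths of closed geodesics and the same lengths of prime closed geodesics.
\end{thm}

In Section~\ref{sec:volume} we show that they also have the same volume.

\begin{rem}
In particular every closed geodesic of $F$ has index at least $n-1$. In the scaling of the theorem the least length lies in $(1,2]$, and it equals $2$ exactly when $F$ is Zoll.
\end{rem}

Localization to $p$-fold iterates goes back, for closed geodesics, to Hingston \cite{hingston}, and it is central to the recent proofs of the existence of infinitely many closed geodesics \cite{OAI,wang}. The device of dilating an interval of lengths by powers of $p$, until it contains a time at which the homology is known, is due to \c{C}ineli--Ginzburg--G\"urel \cite{CGG} in the setting of star-shaped domains. In a loop space the homology of sublevel sets grows with the level, and the ordinary Smith inequality is too weak for this device. We apply it instead to the difference between a sublevel set and a truncation by degree.

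\tableofcontents

\section{Katok spectra vs.\ closed geodesics of integer length}\label{sec:reduction}

We deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:strata} below, in which Katok metrics do not appear. Throughout, $(M,F)$ is as in Theorem~\ref{thm:main} and
\[
m=n-1 ,
\]
an even number $\ge2$. By the Bott--Samelson theorem for Reeb flows \cite{FLS}, $M$ has the integral cohomology of a compact rank one symmetric space. Since $n$ is odd, $M$ is a homotopy sphere. By Wadsley's theorem \cite{wadsley} there is $T>0$ with $\phi^T=\mathrm{id}$. Thus $\R/T\Z$ acts on $\Sigma$ with finitely many isotropy groups, all finite. Each $Z_t$ is a closed contact submanifold of $\Sigma$, and it depends only on the order of $t$ in $\R/T\Z$.

Let $\mu$ be the number of conjugate points, with multiplicity, in the interval $(0,T]$ along a geodesic. It is the Maslov index of a loop of Lagrangian subspaces, so it does not depend on the geodesic. We call $F$ \emph{normalized} if $\mu=mT$. This can be achieved by scaling.

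For a function $d$ we write $d(t\pm)$ for its one-sided limits.

\begin{thm}\label{thm:strata}
Let $F$ be normalized. Then $T\in\N$, and there is a function $\kappa:(0,\infty)\to\Z_{\ge0}$, vanishing exactly where $Z_t=\emptyset$, with the following properties. Put
\begin{equation}\label{eq:d}
d(t)=n+2\sum_{s\le t}\kappa(s)-2\fl t .
\end{equation}
\begin{enumerate}
\item[(a)] $Z_t=\emptyset$ for $t\le1$.
\item[(b)] Let $Z_t\neq\emptyset$ and $\kappa=\kappa(t)$. If $t\notin\N$, then $Z_t$ has the integral homology of $S^{2\kappa-1}$. If $t\in\N$, then $\kappa$ is even and $Z_t$ has the integral homology of $S^{\kappa-2}\times S^{\kappa-1}$.
\item[(c)] Every geodesic in $Z_t$ has Morse index $d(t-)+1$.
\item[(d)] $d(w-)+d(w+)=2mw$ for every $w\in\N$.
\end{enumerate}
\end{thm}

The passage to Theorem~\ref{thm:main} uses a classical property of the sawtooth function, defined by $((x))=x-\fl x-\frac12$ for $x\notin\Z$ and $((x))=0$ for $x\in\Z$.

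\begin{lem}\label{lem:saw}
If $\sum_{k=1}^{T-1}a_k((kw/T))=0$ for all $w\in\N$, then $a_k=a_{T-k}$ for all $k$.
\end{lem}

\begin{proof}
We must show that $f(w)=\sum_ka_k\sin(2\pi kw/T)$ vanishes on $\Z$. The Fourier series of $((x))$ gives $\sum_{j\ge1}f(jw)/j=0$ for all $w$. If $f\ne0$, let $g$ be the largest value of $\gcd(w,T)$ among those $w$ with $f(w)\ne0$. Then $j\mapsto f(gj)$ is a nonzero odd function supported on the units modulo $T/g$. Hence it is a combination $\sum c_\chi\chi$ of odd Dirichlet characters. Taking $w=gv$ gives $\sum c_\chi L(1,\chi)\chi(v)=0$ for all units $v$. Since $L(1,\chi)\ne0$, all $c_\chi$ vanish, a contradiction.
\end{proof}

\begin{cor}\label{cor:reduction}
Theorem~\ref{thm:strata} implies Theorem~\ref{thm:main}.
\end{cor}

\begin{proof}
Since $T\in\N$, the order $N$ of $t$ in $\R/T\Z$ determines whether $t$ is an integer. So $\kappa(t)$ depends only on $N$. It vanishes if $N$ is large or infinite. Define integers $a_k$, almost all zero, by downward recursion from
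\[
\kappa(T/N)=\sum_{N\mid k}a_k .
\]
By (a), $a_k=0$ for $k\ge T$. By (b), $\sum a_k=\kappa(T)=n+1$, since $\dim\Sigma=2n-1$. Now $\sum_{s\le t}\kappa(s)=\sum a_k\fl{kt/T}$, so (d) reads
\[
mw=2w\Big(\sum_k a_k\frac kT-1\Big)-2\sum_ka_k((kw/T)).
\]
The case $w=T$ shows that the linear terms cancel. Lemma~\ref{lem:saw} then gives $a_k=a_{T-k}$.

If $T/2\le k<T$, no other multiple of $k$ is less than $T$, so $a_k=\kappa(T/k)\ge0$. By symmetry all $a_k$ are nonnegative. If $T$ is even then so is $a_{T/2}$, because $n+1$ is even. The numbers $k/T$, each repeated $a_k$ times, can therefore be listed as $\omega_0,\dots,\omega_n$ with $\omega_j+\omega_{n-j}=1$, and
\begin{equation}\label{eq:kappa}
\kappa(t)=\#\{j:\ t\omega_j\in\Z\}.
\end{equation}

The manifold $Z_t(F_\omega)$ is the link of the quadric $\sum z_jz_{n-j}=0$ in a coordinate subspace of dimension $\kappa(t)$. This subspace is isotropic if $t\notin\N$, and nondegenerate of even dimension if $t\in\N$. So the link is a sphere or a Stiefel manifold, with the homology listed in (b). By (d), normalization is characterized by $\sum_{s\le t}\kappa(s)\sim(n+1)t/2$. Hence $F_\omega$ is normalized too, and the indices agree by (c).

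Finally, $t$ is a prime length if and only if $Z_t$ is not the union of the $Z_{t/q}$, $q$ prime. If $Z_t$ is connected, this is decided by dimensions. Otherwise $Z_t$ consists of two circles, and it is decided by the numbers of circles in the sets $Z_{t/q}$ and $Z_{t/q}\cap Z_{t/q'}=Z_{t/qq'}$, $q\neq q'$. These data agree for the two metrics.
\end{proof}

\section{The defect complex $Y(t,i)$}\label{sec:defect}

We now define a chain complex $Y(t,i)$ which measures how far a sublevel set is from a truncation of loop homology. In Section~\ref{sec:results} we state two theorems about it and derive Theorem~\ref{thm:strata} from them. They are proved in Section~\ref{sec:computations}. Homology has integer coefficients unless indicated.

\smallskip
{\bf Sublevel sets.}
Let $\Lambda=H^1(\R/\Z,M)$ and $\|\gamma\|=(\int F(\dot\gamma)^2)^{1/2}$. Put $\Lambda^t=\{\|\gamma\|\le t\}$ and $\Lambda^{<t}=\{\|\gamma\|<t\}$. Call $t>0$ \emph{regular} if $Z_t=\emptyset$. We write $\Lambda^{t\pm}$ for $\Lambda^{t\pm\epsilon}$ with $\epsilon$ small. Rotation of loops defines the operator $\Delta$ of degree one on the homology of any invariant pair.

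We use the standard Morse theory of the Finsler energy \cite{rademacher}. In particular, sublevel sets of loops or paths retract to compact finite-dimensional spaces of broken geodesics. On these the energy is $C^1$, and it is smooth near nonconstant geodesics. For loops the retraction is $\Z_p$-equivariant if $p$ divides the number of break points.

Since $\phi$ is periodic, $Z_t$ is a nondegenerate critical manifold. So the complex $L(t)=C_*(\Lambda^{t+},\Lambda^{t-})$ satisfies
\begin{equation}\label{eq:MB}
H_*(L(t))=\bigoplus_Z H_*(\Lambda^{<t}\cup Z,\Lambda^{<t})\cong\bigoplus_ZH_{*-\operatorname{ind}Z}(Z;o_Z).
\end{equation}
Here $Z$ runs over the components of $Z_t$, and $o_Z$ is the orientation system of the negative bundle. This bundle is equivariant, so up to sign $\Delta$ corresponds to the operator of the circle action $\theta\mapsto\phi^{t\theta}$ on $Z_t$.

All the indices in \eqref{eq:MB} are {\bf even}.\footnote{For Riemannian metrics this is Wilking's index parity theorem \cite{wilking}.} Indeed, on an orientable manifold the Morse index of a closed geodesic equals the Maslov-type index of its linearized flow, a path in $\mathrm{Sp}(2m)$ \cite{liu,long}. Here the path ends at a matrix of finite order. After conjugation it is therefore homotopic, with fixed ends, to a direct sum of rotations through angles $2\pi\theta_1,\dots,2\pi\theta_m$. Its index is $\sum_j(2\lceil\theta_j\rceil-1)$, and $m$ is even.

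\smallskip
{\bf Loop homology.}
For statements which do not involve $F$ we may replace $\Lambda$ by the continuous loop space of $S^n$. View $S^n$ as the reduced suspension of $X=S^m$, so that each point of $X$ defines a based loop. This family represents the generator $u$ of the Pontryagin ring $H_*(\Omega)=\Z[u]$ of the based loop space.

For $w\ge1$ let
\[
N_w=(\R\times X^w)\big/\,(s+1,\xi_1,\dots,\xi_w)\sim(s,\xi_2,\dots,\xi_w,\xi_1),
\]
a closed orientable manifold (cf.\ Carlsson--Cohen \cite{CC}). Let $\gamma_\xi:\R/w\Z\to S^n$ be the concatenation of the loops $\xi_1,\dots,\xi_w$. Define $f_w:N_w\to\Lambda$ by $f_w[s,\xi](\theta)=\gamma_\xi(s+w\theta)$. This map is equivariant for the circle action $s\mapsto s+w\theta$. Let $x_0$ be the class of a point, and put
\[
x_w=f_{w*}[X^w]\in H_{mw}(\Lambda),\qquad y_w=f_{w*}[N_w]\in H_{mw+1}(\Lambda).
\]
Consider the Wang sequence $H_k(\Omega)\to H_k(\Lambda)\to H_{k-n}(\Omega)$. The class $x_w$ is the image of $u^w$. The class $y_w$ maps to $\pm u^{w-1}$, since the loops of $N_w$ which start at a given generic point form a copy of $X^{w-1}$. Hence the Wang differential vanishes, and these classes form a basis of $V=H_*(\Lambda)$. Note that $y_1=\pm[M]$, as the constant loops are a retract of $\Lambda$. The action map $S^1\times X^w\to N_w$ has degree $\pm w$, so
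\begin{equation}\label{eq:BV}
\Delta x_w=\pm w\,y_w .
\end{equation}
The map to $H_{*-n}(\Omega)$ takes the loop product to the Pontryagin product \cite{CS}, so
\begin{equation}\label{eq:product}
y_w\bullet y_{k+1}=\pm y_{w+k}.
\end{equation}
We also use that, over any field, the loop product of classes coming from $\Lambda^s$ and $\Lambda^t$ comes from $\Lambda^{s+t+\epsilon}$ for every $\epsilon>0$ (\cite{GH}; see \cite{HR} for Finsler metrics).

\smallskip
{\bf The complex.}
For $i\ge0$ let $V_i$ be the part of $V$ in degrees at most $mi+1$. It has basis $x_0,\dots,x_i,y_1,\dots,y_i$. Fix a chain map $C_*(\Lambda)\to V$ inducing the identity on homology, and compose it with the projection to $V_i$. For regular $t$, define $Y(t,i)$ as the shifted mapping cone in the exact triangle
\begin{equation}\label{eq:triangle}
Y(t,i)\to C_*(\Lambda^t)\to V_i\to Y(t,i)[1].
\end{equation}
Its homology is finitely generated. For a prime $p$ put
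\[
\delta_p(t,i)=\dim H_*(Y(t,i);\F_p).
\]
This is the sum of the dimensions of the kernel and the cokernel of $H_*(\Lambda^t;\F_p)\to V_i\otimes\F_p$. Since $M$ and all $Z_s$ are odd-dimensional, $\chi(\Lambda^t)=0$. Thus $\chi(Y(t,i))=-1$.

\smallskip
{\bf Localization.}
Let $G=\Z_p$, let $v$ generate $H^2(G;\F_p)$, and put $R=H^*(G;\F_p)[v^{-1}]$. For a bounded below cochain complex $K$ of $\F_p[G]$-modules put $\Tate(K)=H^*_G(K)[v^{-1}]$. For a $G$-space or $G$-pair we apply this to singular cochains. The \emph{rank} $\rk$ of a graded $R$-module will mean half the sum of its dimensions in degrees $0$ and $1$, so that $\rk R=1$. We use the following facts \cite{AP}.
\begin{itemize}
\item $\Tate$ takes exact triangles to long exact sequences.
\item $\rk\Tate(K)\le\dim H^*(K)$.
\item For a finite $G$-complex or pair, restriction to the fixed set is an isomorphism on $\Tate$.
\end{itemize}
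Let $G$ act on $\Lambda$ by rotation. The $p$-fold iteration map identifies $\Lambda$ with $\Lambda^G$, and $\Lambda^{t/p}$ with $(\Lambda^t)^G$. If $t$ is regular then so is $t/p$, and the broken geodesic model gives
\begin{equation}\label{eq:loc}
\Tate(\Lambda^t)\cong H^*(\Lambda^{t/p};\F_p)\otimes R .
\end{equation}

\subsection{Results for $Y(t,i)$: application to the manifolds $Z_t$}\label{sec:results}

From now on $F$ is normalized. The first theorem describes sublevel sets just after a full period.

\begin{thm}\label{thm:period}
$T$ is an integer, and there is $\epsilon_0\in(0,1)$ with the following property. If $j\in\N$ and $jT<t<jT+\epsilon_0$, then $t$ is regular and $H_*(\Lambda^t)\to V$ is injective with image $V_{jT}\oplus\Z y_{jT+1}$.
\end{thm}

The second carries information from large levels to small ones.

\begin{thm}\label{thm:smith}
For every prime $p$, regular $t$ and $i\ge0$,
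\[
\delta_p(t/p,\fl{i/p})\le\delta_p(t,i).
\]
\end{thm}

\begin{cor}\label{cor:rankone}
If $t\notin\N$ is regular, then $H_*(Y(t,\fl t))$ is a single copy of $\Z$, in an odd degree.
\end{cor}

\begin{proof}
Let $I$ be an open interval of regular non-integers around $t$. The function $s\mapsto\delta_p(s,\fl s)$ is constant on $I$. For large $a$, the interval $p^aI$ contains a point $t'$ as in Theorem~\ref{thm:period}, and $\delta_p(t',\fl{t'})=1$. Applying Theorem~\ref{thm:smith} $a$ times gives $\delta_p(t,\fl t)\le1$. This holds for all primes $p$, and the Euler characteristic is $-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strata}]
Let $d(t)$ denote the degree in Corollary~\ref{cor:rankone}. We will see that it is given by \eqref{eq:d}. By \eqref{eq:triangle}, the map $H_k(\Lambda^t)\to V_{\fl t}$ is injective for even $k$, and is onto the degree $k$ part for odd $k$. For $t<1$ its kernel contains $[M]$, so $d=n$ on $(0,1)$.

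\medskip
(I) \emph{A model for $L(t)$.}
Fix $t>0$ and write $d^\pm=d(t\pm)$. The complex $L(t)$ is the cone of $Y(t-,\fl t)\to Y(t+,\fl t)$. If $t\notin\N$, it is therefore equivalent to a complex with two generators:
\[
|g_-|=d^-+1,\quad|g_+|=d^+,\qquad\partial g_-=Cg_+ .
\]
If $t=w\in\N$, put $b=mw$. There is an exact triangle
\[
Y(w-,w)\to Y(w-,w-1)\to\Z x_w\oplus\Z y_w\to Y(w-,w)[1].
\]
Since $d^\pm$ are odd and $b$ is even, $L(w)$ is equivalent to a complex with the generators $g_\pm$ and two more:
\begin{equation}\label{eq:model}
|x|=b,\quad|y|=b+1,\qquad\partial g_-=Ay+Cg_+,\quad\partial x=Bg_+ .
\end{equation}
Here $A,B,C$ are integers, which vanish unless $d^-=b+1$, $d^+=b-1$, $d^+=d^-$ respectively. By construction:
\begin{itemize}
\item the image of $H_{b+1}(\Lambda^{w-})$ in $V$ is generated by $Ay_w$;
\item $\delta_p(w-,w)$ equals $1$ if $p\nmid A$, and $3$ otherwise;
\item $x_w$ comes from $\Lambda^{w+}$ if and only if $B=0$.
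\end{itemize}

In both models the differential goes from even to odd degrees, so $H_*(L(t))$ has no torsion in even degrees. A nontrivial $o_Z$ in \eqref{eq:MB} would contribute $\Z_2$ in the even degree $\operatorname{ind}Z$. Hence all negative bundles are orientable. It follows that
\begin{equation}\label{eq:lowest}
\text{if $Z_t\neq\emptyset$, then $H_*(L(t);\Q)\ne0$ and its lowest degree is even.}
\end{equation}

Let $b_k$ be the rational Betti numbers of $Z_t$, and define
\[
\kappa(t)=\tfrac12\sum_k(-1)^{k+1}k\,b_k+\tfrac14\sum_kb_k .
\]
Each component of $Z_t$ has even index and zero Euler characteristic, so we may use the Betti numbers of $L(t)$ in this formula. If the differential of the model vanishes, $2\kappa$ equals $d^+-d^-$ for $t\notin\N$ and $d^+-d^-+2$ for $t\in\N$. Cancelling a generator of even degree $k$ against one of degree $k-1$ does not change $\kappa$. So these equalities always hold, and this proves \eqref{eq:d}.

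For $t\notin\N$ with $Z_t\ne\emptyset$, \eqref{eq:lowest} gives $C=0$. Then $Z_t$ is an integral homology sphere of index $d^-+1$ and dimension $d^+-d^--1=2\kappa-1$. This proves (b) and (c) for such $t$. It also shows that $Z_t=\emptyset$ for $t<1$, since $d$ is constant there.

The jump of $d$ at $t$ depends only on $Z_t$ and on whether $t\in\N$. It is thus unchanged by $t\mapsto t+T$ and $t\mapsto T-t$. Theorem~\ref{thm:period} gives $d(T+)=mT+n$. Since $\Sigma$ has the homology of $S^m\times S^n$, we have $\kappa(T)=n+1$, and so $d(T-)=mT-n$. Together with $d(0+)=n$ this yields
\[
d(t)+d(t')=m(t+t')\qquad\text{whenever }t+t'\in T\Z .
\]
Call $w'\in\N$ a \emph{mirror} of $w\in\N$ if $w'\equiv-w\pmod T$. Then
\begin{equation}\label{eq:mirror}
Z_{w'}=Z_w,\qquad d(w'\mp)-mw'=-\big(d(w\pm)-mw\big).
\end{equation}

If $Z_w=\emptyset$, the complex \eqref{eq:model} is acyclic. Then $A,B\neq0$, so $d^\mp=b\pm1$ and (d) holds. It remains to treat integers with $Z_w\ne\emptyset$, and to show that $1$ is not among them.

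\medskip
(II) \emph{If $A\ne0$ at $w$, then $Z_w=\emptyset$.}
Let $w'$ be a mirror of $w$. By Dirichlet's theorem there is a prime $q\equiv-1\pmod T$ with $q\nmid A$ and $qw'>w$. Then $qw'=w+jT$ for some $j\in\N$.

Over $\F_q$ the class $y_w$ comes from a level strictly below $w$. By Theorem~\ref{thm:period}, $y_{jT+1}$ comes from every level above $jT$. By \eqref{eq:product}, $y_{qw'}$ comes from a level strictly below $qw'$. Hence $\delta_q(qw'-,qw')=1$. Theorem~\ref{thm:smith} gives $\delta_q(w'-,w')\le1$, so $A\ne0$ at $w'$ as well.

Thus $d(w-)=b+1$ and $d(w'-)=mw'+1$, and \eqref{eq:mirror} gives $d(w+)=b-1$. In \eqref{eq:model} the generators $g_-$ and $y$ cancel over $\Q$. The remaining ones have degrees $b-1$ and $b$. By \eqref{eq:lowest}, $Z_w=\emptyset$.

Since $y_1=\pm[M]$, we have $A\ne0$ at $w=1$. This completes the proof of (a).

\medskip
(III) \emph{The operator $\Delta$ on $L(w)$.}
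For the rest of the proof let $Z_w\ne\emptyset$. By (II), $A=0$ at $w$ and at its mirrors. If $B\ne0$ both at $w$ and at a mirror, then $d^+=b-1$ and $d^-=b+1$. The rational homology of $L(w)$ then lies in degrees $b+1$ and $b+2$, against \eqref{eq:lowest}. After passing to a mirror we may therefore assume $A=B=0$.

As $V_{w-1}$ vanishes in degree $b$, the triangle \eqref{eq:triangle} shows that $H_b(\Lambda^{w-})=0$ and that $H_{b-1}(\Lambda^{w-})$ is torsion-free. Since $B=0$, the group $H_b(\Lambda^{w+})$ is generated by a lift of $x_w$. Its image $\bar x\neq0$ generates the kernel of the boundary map
\[
\partial_w:H_b(L(w))\to H_{b-1}(\Lambda^{w-}).
\]
Since $A=0$, the surjection $H_{b+1}(\Lambda^{w+})\to\Z y_w$ descends to a surjection $\psi:H_{b+1}(L(w))\to\Z y_w$. By \eqref{eq:BV},
\begin{equation}\label{eq:psi}
\psi(\Delta\bar x)=\pm w\,y_w .
\end{equation}

Suppose a component $O$ of $Z_w$ is a circle of index $b$. Let $o_0\in H_b(L(w))$ and $o_1\in H_{b+1}(L(w))$ be its two generators. We claim:
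\begin{equation}\label{eq:circle}
\text{it is impossible that both $H_{b+1}(L(w))=\Z o_1$ and $\partial_wo_0=0$.}
\end{equation}
Indeed, in that case $\bar x=\pm o_0$ and $\psi$ is an isomorphism. If $O$ consists of $k$-fold iterates of a prime geodesic, then $\Delta o_0=\pm ko_1$, so \eqref{eq:psi} gives $k=w$. The prime geodesic then has length $1$, contradicting (a).

Note that $\partial_wo_0=0$ is automatic when $H_b(L(w))=\Z o_0$, because $\partial_w$ has nonzero kernel and torsion-free target. If $C\ne0$, the rational homology of $L(w)$ is spanned by $x$ and $y$, so $Z_w$ is a single circle of index $b$. This is excluded by \eqref{eq:circle}. Therefore $H_*(L(w))$ is free of rank four, with generators in degrees
\[
d^-+1,\quad b,\quad b+1,\quad d^+ .
\]
The rank depends only on $Z_w$. So $A=B=C=0$, and the conclusions of this step hold, at every positive integer congruent to $\pm w$ modulo $T$.

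\medskip
(IV) \emph{The case where $Z_w$ is connected.}
Poincar\'e duality pairs the two even degrees with the two odd ones. So either $d^-+d^+=2b$, or $d^+=d^-+2$.

In the second case $d^+\ne b+1$, since $Z_w$ is connected. Passing to a mirror, we may assume $d^+<b$. Then $b+1$ is the top degree, and by \eqref{eq:psi} the operator $\Delta$ maps nontrivially to the top homology of $Z_w$. Let $\lambda$ be the contact form and $\dim Z_w=2l+1\ge3$. On invariant forms the dual of $\Delta$ is a multiple of contraction with the geodesic vector field. This sends the volume form $\lambda\wedge(d\lambda)^l$ to the exact form $(d\lambda)^l$, a contradiction.

Hence $d^-+d^+=2b$, which is (d), and $d^\pm=b\pm(\kappa-1)$. In particular $\kappa$ is even. The lowest degree is even, and it is not $b$, since $Z_w$ is not a circle. So the index is $d^-+1$, and the homology of $Z_w$ lies in degrees $0,\kappa-2,\kappa-1,2\kappa-3$. This proves (b) and (c).

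\medskip
(V) \emph{The case where $Z_w$ is disconnected.}
Now $Z_w$ is a union of two integral homology spheres. By \eqref{eq:psi}, one of them is a circle $O$ of index $b$. The other contributes the degrees $d^-+1<d^+$. If $d^\pm=b\pm1$, then $Z_w$ consists of two circles of index $b$, and (b), (c), (d) hold with $\kappa=2$.

Suppose not. Passing to a mirror, we may assume $d^+\ne b+1$, so that $H_{b+1}(L(w))=\Z o_1$. By \eqref{eq:circle}, $\partial_wo_0\neq0$. Hence $H_b(L(w))$ has rank two, that is, $d^-=b-1$ and $d^+>b+1$. In particular $O$ is the only circle in $Z_w$.

Let $q\equiv-1\pmod T$ be prime and $G=\Z_q$. Then $qw$ is a mirror of $w$. The $q$-fold iterate $O^q$ is the only circle at level $qw$, so it has index $qb$. By \eqref{eq:mirror}, $d(qw-)<qb-1$. By \eqref{eq:triangle}, $H_*(\Lambda^{<qw};\F_q)$ vanishes above degree $qb-1$, and in that degree it injects into $H_*(\Lambda;\F_q)$. Consider the connecting morphism
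\[
C_*(\Lambda^{<qw}\cup O^q,\Lambda^{<qw};\F_q)\to C_*(\Lambda^{<qw};\F_q)[1]
\]
in the derived category of $\F_q[G]$-modules. Its source has homology in degrees $\ge qb$, and its target has homology in degrees $\le qb$. So it is determined by its effect on $H_{qb}$, which is zero by the injectivity just noted.

The connecting map on $\Tate$ therefore vanishes. Restrict to the fixed pair $(\Lambda^{<w}\cup O,\Lambda^{<w})$. By \eqref{eq:loc}, the connecting map of this pair vanishes over $\F_q$. Hence $\partial_wo_0$ is divisible by $q$. This holds for infinitely many primes $q$, so $\partial_wo_0=0$, a contradiction.
\end{proof}

\subsection{Computations for $Y(t,i)$}\label{sec:computations}

\begin{proof}[Proof of Theorem~\ref{thm:period}]
Take $\epsilon_0<1$ smaller than the injectivity radius. Since $jT$ is also a period, it suffices to treat $j=1$. Let $T<t<T+\epsilon_0$. A geodesic segment of length $T+s$ is a closed geodesic followed by a segment of length $s$. In particular no geodesic loop has length $t$.

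Fix $a\in M$. Let $P^s$ be the space of paths from $a$ of norm at most $s$, and let $\Omega^s(a,a')$ be its fibre over the endpoint $a'$. We work with broken geodesics. By Ehresmann's theorem, $P^s\to M$ is a fibre bundle away from the endpoints of geodesics of length exactly $s$. For $T<s<T+\epsilon_0$ those endpoints form the sphere of radius $s-T$ about $a$.

Time $T$ is conjugate to $0$ with multiplicity $m$. By the Morse index theorem, segments shorter than $T$ have index at most $\mu-m$, and segments longer than $T$ have index at least $\mu$. For generic $a'$ all segments from $a$ to $a'$ are nondegenerate. Since $m\ge2$, those shorter than $T$ build a subcomplex whose homology maps isomorphically to $H_{\le\mu-m}(\Omega)$. If $a'$ is near $a$, exactly one further segment has length at most $t$, and its index is $\mu$. By local triviality,
\begin{equation}\label{eq:based}
H_*(\Omega^t(a,a))\cong H_{\le\mu-m}(\Omega)\oplus\Z\vartheta,\qquad|\vartheta|=\mu .
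\end{equation}

To identify $\vartheta$, put $w=\fl{\mu/m}\ge1$. Let $\epsilon$ be small and let $D$ be the ball of radius $2\epsilon$ about $a$. The bundle $P^{T+\epsilon}$ is trivial over the contractible set $M\setminus\operatorname{int}D$, and its fibre there carries $u^{w-1}$. This gives a class $[\partial D]\times u^{w-1}$ in $P^{T+\epsilon}|_{\partial D}$. Close up the paths by short geodesics back to $a$. For small $\epsilon$ we obtain a class in $H_{mw}(\Omega^t(a,a))$. Its image in $H_{mw}(\Omega)$ is the Wang differential of $u^{w-1}$ for the path fibration. The path space is contractible, so this image is $\pm u^w$. Since $mw>\mu-m$, \eqref{eq:based} forces $mw=\mu$ and $\vartheta\mapsto\pm u^w$.

Thus $T=w$ is an integer, and $H_*(\Omega^t(a,a))$ maps isomorphically to the span of $1,u,\dots,u^T$. As no geodesic loop has length $t$, evaluation $\Lambda^t\to M$ is a fibre bundle with fibre $\Omega^t(a,a)$. Compare its Wang sequence with that of $\Lambda$. Its differential vanishes too, so $H_*(\Lambda^t)$ maps isomorphically to the span of $x_0,\dots,x_T,y_1,\dots,y_{T+1}$.
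\end{proof}

For the rest of this section $G=\Z_p$ and coefficients are in $\F_p$. Let $\tau_i\subset C^*(\Lambda)$ consist of all cochains of degree at most $mi$ and the cocycles of degree $mi+1$. It is a $G$-invariant subcomplex with cohomology $V^i:=H^{\le mi+1}(\Lambda)$, the dual of $V_i\otimes\F_p$. Restriction to the fixed set defines
\[
r: \Tate(\tau_i)\to\Tate(\Lambda^G)=H^*(\Lambda)\otimes R .
\]
Theorem~\ref{thm:smith} rests on the following:

\begin{lem}\label{lem:truncation}
$r$ is an isomorphism onto $V^{\fl{i/p}}\otimes R$.
\end{lem}

\begin{proof}
(I) \emph{If $p\nmid i$, then $\Tate(\tau_i/\tau_{i-1})=0$.}
Let $N_i'\subset N_i$ be the set where some $\xi_j$ is the base point. It has dimension $m(i-1)+1<mi$, and its complement is an oriented vector bundle of rank $mi$ over a circle. Let $K$ be the quotient of $C^*(N_i)$ by the cochains of degree less than $mi$ and their coboundaries. Then the $G$-maps
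\[
\tau_i/\tau_{i-1}\xrightarrow{\ f_i^*\ }K\longleftarrow C^*(N_i,N_i')
\]
are quasi-isomorphisms. Indeed, all three complexes have two-dimensional cohomology, detected by $[X^i]$ and $[N_i]$. For $p\nmid i$ the group $G$ acts freely on $N_i$, so $\Tate(N_i,N_i')=0$.

\medskip
(II) \emph{The image of $r$ lies in $V^{\fl{i/p}}\otimes R$.}
By (I) we may assume $p\mid i$. Multiplication by $v$ maps $H^k_G(\tau_i)$ onto $H_G^{k+2}(\tau_i)$ for $k\ge mi+1$. So it suffices to take a class in $H_G^k(\Lambda)$ with $k\le mi+2$, and to show that its restriction to the fixed set vanishes on $x_w$ and $y_w$ for each $w>i/p$. Note that $k<mpw$.

The group $G$ acts on $N_{pw}$ fibrewise, shifting the coordinates of $X^{pw}$ by multiples of $w$. Its fixed set is $N_w$, on which $f_{pw}$ is the $p$-fold iterate of $f_w$. It is therefore enough to show that every class in
\[
H^k_G(N_{pw})=H^k_{\Z\times G}(X^{pw})
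\]
restricts to an element of $H^{<mw}(N_w)\otimes R$.

For $S\subset\Z/pw$, let $W_S\subset X^S$ be the set where some coordinate is the base point. By the K\"unneth formula, the projections give a $(\Z\times G)$-equivariant quasi-isomorphism
\[
\bigoplus_SC^*(X^S,W_S)\to C^*(X^{pw}).
\]
Split the sum into three invariant parts.
\begin{itemize}
\item The term $S=\Z/pw$ has no equivariant cohomology in degrees less than $mpw$.
\item The terms for which $S$ is not $G$-invariant are permuted freely by $G$. Their equivariant cohomology is bounded, hence killed by a power of $v$. It restricts to zero.
\item The remaining $S$ are the preimages of the proper subsets $S'\subset\Z/w$. On their sum, restriction to $X^w$ factors through $\bigoplus_{S'}C^*(X^{S'},W_{S'})$. The group $G$ acts trivially on this complex, and its $\Z$-equivariant cohomology lies in degrees at most $m(w-1)+1<mw$.
\end{itemize}
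This proves (II).

\medskip
(III) \emph{Counting ranks.}
We have $\rk\Tate(\tau_0)=1$. From $\tau_{i-1}$ to $\tau_i$ nothing changes if $p\nmid i$. If $p\mid i$ the rank increases by at most $2$, with equality only if $\Tate(\tau_{i-1})\to\Tate(\tau_i)$ is injective. So $\rk\Tate(\tau_i)\le2\fl{i/p}+1$.

Take $i=pjT$ and $t$ slightly larger than $i$. By Theorem~\ref{thm:period}, the cone of $\tau_i\to C^*(\Lambda^t)$ has one-dimensional cohomology. So the ranks of the kernel and cokernel of $\Tate(\tau_i)\to\Tate(\Lambda^t)$ add up to at most $1$. The source has rank at most $2jT+1$. The target has rank $2jT+2$, by \eqref{eq:loc} and Theorem~\ref{thm:period}. Hence the map is injective and the source has rank exactly $2jT+1$.

This map factors through $r$. Moreover all earlier increases in rank must have been maximal. Since $j$ is arbitrary, for every $i$ the map $r$ is injective and $\rk\Tate(\tau_i)=2\fl{i/p}+1=\dim V^{\fl{i/p}}$. With (II) this proves the lemma.
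\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smith}]
Let $K$ be the cone of $\tau_i\to C^*(\Lambda^t)$. Then $\dim H^*(K)=\delta_p(t,i)$. By Lemma~\ref{lem:truncation} and \eqref{eq:loc}, the map $\Tate(\tau_i)\to\Tate(\Lambda^t)$ is the restriction $V^{\fl{i/p}}\to H^*(\Lambda^{t/p})$ tensored with $R$. Therefore
\[
\delta_p(t/p,\fl{i/p})=\rk\Tate(K)\le\dim H^*(K)=\delta_p(t,i).\qedhere
\]
\end{proof}

\section{Volume and the length spectrum}\label{sec:volume}

Weinstein \cite{weinstein} for even $n$, and Yang \cite{yang} for odd $n$, proved that a Zoll sphere has the volume of the round sphere with the same prime length. The results above give the corresponding statement for Besse metrics. Let $\lambda$ be the Hilbert contact form on $\Sigma$. The Holmes--Thompson volume of $F$ is a dimensional constant times $\operatorname{vol}(\Sigma)=\int_\Sigma\lambda\wedge(d\lambda)^m$.

\begin{prop}
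If $F$ is normalized and $\omega$ is as in \eqref{eq:kappa}, then
\[
\operatorname{vol}(\Sigma)=\frac1{\omega_0\omega_1\cdots\omega_n}.
\]
In particular $F$ and $F_\omega$ have the same volume.
\end{prop}

\begin{proof}
Let $\Gamma=\R/T\Z$ and $k_j=T\omega_j\in\N$. For large $l$ the groups $H^l_\Gamma(\Sigma;\Z)$ are finite. We compute $h=|H_\Gamma^{2l}(\Sigma)|/|H_\Gamma^{2l+1}(\Sigma)|$ in two ways.

First, $\chi(Z_t/\Gamma)=\kappa(t)$. This follows from Theorem~\ref{thm:strata}(b) and the rational Gysin sequence, since the top power of the Euler class is nonzero on each component of $Z_t/\Gamma$. In a $\Gamma$-cell decomposition of $\Sigma$, a cell $(\Gamma/\Z_k)\times D^s$ contributes the factor $k^{(-1)^s}$ to $h$. So the exponent of a prime $p$ in $h$ is
\[
\sum_{a\ge1}\chi(Z_{T/p^a}/\Gamma)=\sum_{a\ge1}\#\{j:\ p^a\mid k_j\}.
\]
Thus $h=\prod k_j$.

Second, use the Borel spectral sequence $E_2=H^*(\Sigma)[e]$, $|e|=2$. Let $1,\alpha,\beta,\sigma$ generate $H^*(\Sigma)$ in degrees $0,m,n,2n-1$. At $w=T$, the class $\bar x$ in \eqref{eq:psi} is a generator and $\psi$ is an isomorphism. So $\Delta:H_m(\Sigma)\to H_n(\Sigma)$ is multiplication by $\pm T$, that is, $d_2\beta=\pm Te\alpha$. Next $\sigma$ maps to an element of some order $\rho$ in the row $(\Z/T)\alpha$, and $\rho\sigma$ transgresses to $ce^n$ with $c\ne0$. There are no other differentials, so $h=T|c|/\rho$.

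Finally, put $\eta=\lambda/T$. In the Cartan model, $\eta\sum_{j=0}^me^{m-j}(d\eta)^j$ has differential $-e^n$, and its top component has integral $\operatorname{vol}(\Sigma)/T^n$. Hence $|c|/\rho=T^n/\operatorname{vol}(\Sigma)$, and $\prod k_j=T^{n+1}/\operatorname{vol}(\Sigma)$.
\end{proof}

\paragraph{Future work}
Our proof does not cover even dimensions. On an even-dimensional sphere the classes $x_w$ with $w>0$ even have order two. So at even lengths the odd primes used in steps (II) and (V) of the proof of Theorem~\ref{thm:strata} do not detect them. We expect that Besse metrics on these spheres also have Katok spectra. Another direction is to replace Finsler metrics by arbitrary periodic Reeb flows on the unit cotangent bundle, using filtered symplectic homology in place of sublevel sets.

\end{document}
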